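\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\kk}{\Bbbk}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sa}{\mathsf{c}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\one}{\mathbf{1}}
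\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\RT}{RT}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ptr}{ptr}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\ch}{ch}

\title[A categorification of the Reshetikhin--Turaev functor]{A categorification of the Reshetikhin--Turaev functor of $U_q(\gl_{m|n})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all $m$ and $n$ we categorify the action of oriented tangles on tensor products of the vector representation of $U_q(\gl_{m|n})$ and its dual. Weight spaces are lifted to categories of matrix factorizations on varieties of framed quiver representations with two flags. Crossings, cups and caps are lifted to Fourier--Mukai functors.
\end{abstract}

\maketitle

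\section{Introduction}

For $\gl_n$, the Reshetikhin--Turaev functor has been lifted to a functor-valued invariant of tangles by Khovanov \cite{Kh} ($n=2$), Cautis and Kamnitzer \cite{CK}, Webster \cite{We} and others. For $\gl_{1|1}$ there are constructions that come from Heegaard Floer theory \cite{EPV,OS}. For general $\gl_{m|n}$, Oblomkov and Rozansky \cite{OR22} define a homology of closed braids. Aganagic, LePage and Rap\v{c}\'ak \cite{ALR} propose a Floer theory of links, and give the details for $\gl_{1|1}$ and $\mathfrak{su}_2$. The triply graded homology, whose original complexes fail a Reidemeister move \cite{Ab}, was recently extended to tangles by Ballinger and Conners \cite{BC}.

The categorifications of tensor powers in \cite{Sa,OR25} do not involve the dual of the vector representation, so they have no cups or caps. When $m,n>0$ the dual is not a twisted exterior power, and the usual reduction to upward strands is not available. In \cite[\S3]{OR25} it is conjectured that duals can be included if coherent sheaves are replaced by matrix factorizations.

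We construct categories of matrix factorizations for all weight spaces of all mixed tensor products, and lift the action of all oriented tangles to them. To our knowledge this is the first such lift for $m,n>0$ beyond $\gl_{1|1}$. We do not lift the Chevalley generators, which commute with this action.

\subsection{The category of tangles}
Tangles are oriented and unframed. Their boundaries are sequences $\mathbf b$ of signs, with $+$ for an upward strand. We write $s$ and $r$ for the numbers of minuses and pluses in $\mathbf b$.

In a \emph{sorted} sequence $(-^s,+^r)$ we call the gap between the minuses and the pluses the \emph{wall}. The strands of each orientation are numbered starting from the wall. There are four kinds of \emph{standard tangles} between sorted sequences: the positive crossing $\sigma_i$ of the upward strands $i,i+1$, the positive crossing $\sigma_i^*$ of the downward strands $i,i+1$, the cup $\su$ at the wall, and the cap $\sa$ at the wall.

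\subsection{Representation theory}
Put $d=m+n\ge1$ and $\eta=(-1)^{m-1}$. An index $j\in\{1,\dots,d\}$ is \emph{even} if $j\le m$ and \emph{odd} otherwise. Let $\kk$ be an algebraic closure of $\mathbb Q(q,z_1,\dots,z_d)$.

Let $V$ be the vector representation of $U_q(\gl_{m|n})$ over $\kk$, with weights $\epsilon_1,\dots,\epsilon_d$ and with its parity reversed $m-1$ times. The reversal is a sign convention: it multiplies a link invariant by $\eta$ for each component. If $\check R$ is the braiding of $V\otimes V$, then $T=\eta\check R$ satisfies $T-T^{-1}=q-q^{-1}$. It acts on the square of the $j$-th basis vector by $q$ for even $j$ and by $-q^{-1}$ for odd $j$. The twist of $V$ is $q^{m-n}$.

The Reshetikhin--Turaev functor $\RT$ sends $\mathbf b$ to the corresponding tensor product $V^{\mathbf b}$ of copies of $V$ and $V^*$, and a positive crossing to $q^{n-m}\check R$; see for example \cite{QS}. It preserves the weight spaces $V^{\mathbf b}_\mu$. Here $\mu\in\ZZ^d$ and $|\mu|:=\sum\mu_j=r-s$.

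\subsection{Categories}
Consider the following data on $\CC^N$:
\begin{itemize}
\item complete flags $F_1,F_2$, with $\dim F_a^i=i$;
\item operators $X_1,X_2,Y$ such that $X_a$ preserves $F_a$;
\item vectors $I_1,\dots,I_d$ and covectors $J_1,\dots,J_d$.
\end{itemize}
The data are \emph{stable} if the $I_j$ generate $\CC^N$ under $X_1,X_2,Y$. The group $\GL_N$ acts freely on stable data, and the quotient $Z_N$ is a smooth quasi-projective variety. Its tautological bundle is denoted by $\cV$. The parity enters through the potential
\begin{equation}\label{eq:W}
W=\tr Y(X_1-X_2)+\sum_{j=1}^dJ_jt_jI_j,\qquad
(t_j,\bar t_j)=\begin{cases}(Y,X_1),& j\text{ even},\\ (X_1,Y),& j\text{ odd}.\end{cases}
\end{equation}
Let $\TT$ be the torus with basic characters $q,\chi,z_1,\dots,z_d$. It acts on $Z_N$ so that the matrix entries have weights
\[
\wt X_a=q^{-2},\qquad \wt Y=q^2\chi,\qquad \wt I_j=z_j^{-1},\qquad \wt J_j=\chi z_j/\wt t_j .
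\]
Thus $W$ has weight $\chi$. We put $\TT_0=\ker\chi$ and $\varpi=\prod_j\wt t_j=q^{2(m-n)}\chi^m$.

For $\nu\in\ZZ_{\ge0}^d$, list the vectors $\bar t_j^{\,k}I_j$ with $0\le k<\nu_j$ in the lexicographic order of $(j,k)$. A flag $F$ is \emph{transverse to $\nu$} if, for each $i\le|\nu|$, the first $i$ of these vectors span a complement to $F^{N-i}$. Write $\mu=\mu^+-\mu^-$ with $\mu^\pm\ge0$ of disjoint supports. Given $s,r$ with $r-s=|\mu|$, put $N=r+|\mu^-|=s+|\mu^+|$ and define the open set
\[
U^\mu(s,r)=\{F_1\text{ is transverse to }\mu^-,\ F_2\text{ is transverse to }\mu^+\}\subset Z_N .
\]
For $\mu=0$ it is all of $Z_N$.

Let $\MF(U)$ be the derived category of $\TT$-equivariant coherent factorizations of $W$ on $U$. A closed loop will have infinite-dimensional homology when $m>0$, so we enlarge this category slightly. Inside the coderived category of quasi-coherent factorizations, let $\cC(U)$ be the triangulated subcategory generated by the direct images of objects of $\MF(U\times\mathbb A^k)$, $k\ge0$. Here the coordinates of $\mathbb A^k$ have weight $q^{-2}$. We set
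\[
\cC^\mu(s,r)=\cC\bigl(U^\mu(s,r)\bigr),\qquad
\bK(U)=K_0\bigl(\cC(U)\bigr)\otimes_{\ZZ[q^{\pm1},z_j^{\pm1}]}\kk .
\]

\subsection{Functors}
Let $\Gamma_{a,i}\subset Z_N\times Z_N$ consist of the pairs of points that agree except possibly in $F_a^i$, and satisfy the following condition. If $L,L'$ are the two lines that they define in $K=F_a^{i+1}/F_a^{i-1}$, then the eigenvalue of $X_a$ on $L'$ equals its eigenvalue on $K/L$. The condition is symmetric in $L,L'$. Let $g_{a,i}$ be the functor with kernel $\cO_{\Gamma_{a,i}}$, and put
\[
\sigma_i=q^{n-m+1}g_{1,i}[m-1],\qquad \sigma^*_i=q^{n-m+1}g_{2,i}[m-1].
\]

Let $A=\mathbb A^3$, with coordinates $x_1,x_2,y$ of weights $q^{-2},q^{-2},q^2\chi$ and with potential $y(x_1-x_2)$. The Hecke correspondence is
\[
Z_N\times A\xleftarrow{\ p\ }P_N\xrightarrow{\ \iota\ }Z_{N+1},\qquad
P_N=\{\ell:=F_1^1=F_2^1,\ Y\ell\subset\ell,\ J\ell=0\}.
\]
The map $p$ records the quotient by $\ell$ and the eigenvalues of $X_1,X_2,Y$ on $\ell$. The two potentials agree on $P_N$. Put $\sH=\iota_*p^*\bigl((\det\cV)^2\otimes-\bigr)$ and let $\sH^R$ be its right adjoint. Let $\kappa=\cO_{\{y=0\}}\in\MF(A)$, let $\kappa^\vee$ be the dual factorization, and define
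\[
\su(\cM)=\sH(\cM\boxtimes\kappa),\qquad
\sa(\cM)=q^{n-m-1}\,\mathrm{pr}_{Z_N*}\bigl(\kappa^\vee\otimes\sH^R\cM\bigr)[m].
\]
Up to the normalizing shift, $\sa$ is right adjoint to $\su$.

The transversality conditions involve only the quotients by $F_1^i$, $i\ge r$, and by $F_2^i$, $i\ge s$. Hence the two preimages of the sets $U^\mu$ coincide on $P_N$, on $\Gamma_{1,i}$ for $i<r$, and on $\Gamma_{2,i}$ for $i<s$. The projections of these correspondences are proper (Lemma~\ref{lem:hecke}), and $\kappa^\vee$ is a shift of $\cO_{\{y=0\}}$. So we obtain endofunctors $\sigma_i$ ($i<r$) and $\sigma_i^*$ ($i<s$) of $\cC^\mu(s,r)$, and functors
\[
\su\colon\cC^\mu(s,r)\rightleftarrows\cC^\mu(s+1,r+1)\colon\sa .
\]
They commute with restriction from $Z_N$ to $U^\mu$.

\begin{theorem}\label{thm:main}
The $\sigma_i$ and the $\sigma_i^*$ generate commuting actions of two braid groups, and
\begin{gather}
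\sigma_{i+1}\su\simeq\su\sigma_i,\quad \sigma^*_{i+1}\su\simeq\su\sigma^*_i,\quad
\sa\sigma_{i+1}\simeq\sigma_i\sa,\quad \sa\sigma^*_{i+1}\simeq\sigma^*_i\sa,\label{R0}\\
\sigma_1\su\su\simeq\sigma_1^*\su\su,\qquad \sa\sa\sigma_1\simeq\sa\sa\sigma_1^*,\label{R1}\\
\sa\,\sigma_1^{\pm1}\su\simeq\mathrm{id}\simeq\sa\,(\sigma_1^*)^{\pm1}\su,\label{R2}\\
\sa\,\sigma_1^{\pm1}(\sigma_1^*)^{\mp1}\su\simeq\su\sa.\label{R3}
\end{gather}
These functors extend to an assignment of the category $\cC^\mu(s,r)$ to each sequence $\mathbf b$ with $r-s=|\mu|$, and of an exact functor $\Phi^\mu(\mathcal T)$ to each oriented tangle $\mathcal T$ between such sequences. Up to isomorphism, $\Phi^\mu$ respects composition and depends only on the isotopy class of $\mathcal T$.
\end{theorem}

\begin{theorem}\label{thm:K}
There are isomorphisms $\bK\bigl(U^\mu(s,r)\bigr)\cong V^{\mathbf b}_\mu$ under which $\Phi^\mu(\mathcal T)$ acts as $\RT(\mathcal T)$, for every oriented tangle $\mathcal T$.
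\end{theorem}

The variety $Z_0$ is a point, so a link gives a graded vector space.

\begin{corollary}\label{cor:link}
The cohomology of $\Phi^0(L)(\CC)$ is an invariant of the link $L$. It is finite-dimensional in each $q$-degree, and its Euler characteristic is $\RT(L)$. Up to the shift $q^{n-m-1}[m]$, the homology of the unknot is $\CC[x]/(x^n)$ if $m=0$, and $\CC[x]\oplus q^{2(m-n)}\CC[x][1-2m]$ if $m>0$.
\end{corollary}

\begin{remark}
All functors are derived and $\TT$-equivariant. A function of weight $w$ defines a map $w\cO\to\cO$, and $\chi\cM\simeq\cM[-2]$ for a factorization $\cM$. We use base change, the projection formula and Grothendieck duality for factorizations \cite{BFK,EP}.
\end{remark}

\begin{remark}
Several ingredients are borrowed. The kernels $\cO_{\Gamma_{a,i}}$ are those of Bezrukavnikov and Riche \cite{BR}. Factorizations on stable data with two flags, and the proof of a Markov move by vanishing on projective fibers, go back to \cite{OR16}. The two couplings in \eqref{eq:W} are modeled on the Legendre transform of \cite{RR}. The variety $\fY$ of \S\ref{sec:exchange} is a version of Negu\c{t}'s quadruple space \cite{Ne}, which Zhao \cite{Zh} describes as a blow-up. The comparison of two Koszul complexes whose sections differ by the equation of an exceptional divisor is taken from \cite{OR25}.
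\end{remark}

Theorem~\ref{thm:main} is proved in section~\ref{sec:proof}, and Theorem~\ref{thm:K} in section~\ref{sec:K}. Section~\ref{sec:next} lists what remains open.

\section{Proof of the main theorem}\label{sec:proof}

It is enough to prove the relations on the whole varieties $Z_N$. The isomorphisms below come from isomorphisms of kernels, so they restrict to the sets $U^\mu$.

\subsection{Kernels and potentials}
Let $Z,Z'$ be smooth varieties with potentials $W,W'$. By a \emph{kernel} we mean a shift of an equivariant coherent sheaf on $Z\times Z'$ that is killed by $W'-W$ and has support proper over both factors. Such a sheaf is a factorization of $W'-W$ with zero differential, so it defines a functor.

\begin{lemma}\label{lem:fold}
A composition of functors given by kernels has a finite filtration. Its subquotients are given by the cohomology sheaves of the ordinary convolution of the kernels, each placed in its own degree. In particular, if the convolution is a shifted sheaf, this shifted sheaf is a kernel for the composition.
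\end{lemma}

\begin{proof}
View a kernel as a dg module over the Koszul algebra $\cO[\theta]$, $\partial\theta=W'-W$, with $\theta$ acting by zero. A convolution of such modules is again one, with $\theta$ acting as the sum of the $\theta$'s of the factors. Replacing the differential $\partial$ by $\partial+\theta$ turns a bounded dg module into a factorization. This operation sends quasi-isomorphisms to isomorphisms, and commutes with pull-back, tensor product and push-forward. Now apply it to the canonical truncations of the convolution.
\end{proof}

So an isomorphism between convolutions that are shifted sheaves can be checked with the potential forgotten. In such a computation the indices $a=1,2$ play symmetric roles.

\subsection{The Hecke correspondence and the braid relations}
Put $e=2N+d$. We write $\cV^+$ for the tautological bundle of $Z_{N+1}$, so that $\cV=\cV^+/\ell$ on $P_N$.

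\begin{lemma}\label{lem:hecke}
The map $p$ is a projective bundle with fiber $\PP^{e-1}$, on which $\ell$ has degree $1$. The embedding $\iota$ has codimension $e$. Its normal bundle $\cN$ has a filtration with subquotients
\begin{equation}\label{eq:normal}
\ell^{-1}\otimes\cV,\qquad (\wt Y)^{-1}\ell^{-1}\otimes\cV,\qquad (\wt J_j)^{-1}\ell^{-1}\quad(1\le j\le d),
\end{equation}
and $\det\cN=\chi^{-e}\varpi\,\omega_p$.
\end{lemma}

\begin{proof}
Fix a point of $Z_N\times A$ and a splitting $\cV^+=\ell\oplus\cV$. The flags and $J$ on $\cV^+$ are determined. What remains is the $\ell$-components of $X_1,X_2,Y$ and $I$. A change of splitting $v\in\Hom(\cV,\ell)$ adds to them, up to signs,
\[
\bigl(v(X_1-x_1),\ v(X_2-x_2),\ v(Y-y),\ vI\bigr).
\]
This expression is injective in $v$, because $\cV$ is stable. So the extensions are classified by $\mathcal E\otimes\ell$, where $\mathcal E$ is the rank $e$ bundle
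\[
\mathcal E=\operatorname{coker}\Bigl(\cV^\vee\to(\wt X_1)^{-1}(\cV^\vee)^{\oplus2}\oplus(\wt Y)^{-1}\cV^\vee\oplus\bigoplus_jz_j\cO\Bigr).
\]
A proper invariant subspace of $\cV^+$ that contains the $I_j$ must be a complement to $\ell$. Hence $\cV^+$ is stable exactly when its class is nonzero. Thus $P_N=\PP(\mathcal E)$ and $\omega_p^{-1}=\ell^e\otimes\det\mathcal E$.

The three conditions that define $P_N$ are transverse and give \eqref{eq:normal}. Multiplying the determinants, we get $\det\cN\otimes\omega_p^{-1}=\chi^{-2N}\prod_j(z_j/\wt J_j)=\chi^{-e}\varpi$.
\end{proof}

In particular, $\sH^R=(\det\cV)^{-2}\otimes p_*\bigl(\det\cN\otimes\iota^*(-)\bigr)[-e]$.

The variety $\Gamma_{a,i}$ is a smooth base change, over $\gl_N$, of the correspondence of \cite{BR} on the Grothendieck--Springer resolution. By \cite[\S\S1,4,5]{BR}, the structure sheaves of these correspondences are invertible and satisfy the braid relations, equivariantly and after base change. The functors $g_{1,i}$ and $g_{2,j}$ move different flags, so they commute. With Lemma~\ref{lem:fold} this gives the two braid group actions.

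The variety $\Gamma=\Gamma_{a,i}$ is the divisor in $\PP(K)$ cut out by a section of $q^2\Hom(L',L)$. Therefore the inverse of $g_{a,i}$, which is its right adjoint, has the kernel
\begin{equation}\label{eq:inverse}
q^2\,\cO_\Gamma\otimes L\otimes L'\otimes(\det K)^{-1}.
\end{equation}

The restriction of $\Gamma_{a,i+1}$ to $P_N$ is still a divisor in a $\PP^1$-bundle, and it is the pull-back of $\Gamma_{a,i}$ along $p$. Hence $g_{a,i+1}\sH\simeq\sH g_{a,i}$. This proves \eqref{R0} for $\su$, and the relations for $\sa$ follow by adjunction.

From now on $g_a=g_{a,1}$ and $\ell_a=F_a^1$.

\subsection{Nested cups}
Let $\jmath\colon P\hookrightarrow Z_{N+2}$ be the smooth subvariety on which $K:=F_1^2=F_2^2$, $YK\subset K$ and $JK=0$. Let $\rho\colon P\to Z_N$ be the quotient by $K$. Then $\jmath^*W=\rho^*W+W_K$, where $W_K=\tr_KY(X_1-X_2)$.

On the divisor $\{\ell_1=\ell_2\}\subset P$, let $\mathfrak n\subset\mathfrak b\subset\End K$ be the strictly triangular and the triangular operators. There $W_K$ is the pairing of two sections: the section $(X_1-X_2)|_K$ of $\mathfrak b$, and the section $Y|_K\bmod\mathfrak n$ of $\mathfrak b^\vee$. Both are regular. Let $\Delta$ and $S$ be their zero loci. Composing two Hecke correspondences gives
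\[
\su\su\cM\simeq\jmath_*\Bigl(\rho^*\bigl((\det\cV)^4\otimes\cM\bigr)\otimes\cO_S\otimes(K/\ell_1)^2\Bigr).
\]
The factorizations $\cO_S$ and $\cO_\Delta$ are both represented by the Koszul factorization of this pairing, on $\Lambda^\bullet\mathfrak b$ and on $\Lambda^\bullet\mathfrak b^\vee$ respectively. So $\cO_S\simeq\cO_\Delta\otimes\det\mathfrak b$ up to a shift and a character. Since $\det\mathfrak b=\ell_1\otimes(K/\ell_1)^{-1}$, we can replace $\cO_S\otimes(K/\ell_1)^2$ by $\cO_\Delta\otimes\det K$.

The functors $g_1$ and $g_2$ change neither $\rho$ nor $K$. Each of them replaces $\Delta$ by the subvariety of $P$ on which $X_1|_K=X_2|_K$ and the lines $\ell_1,\ell_2$ satisfy the symmetric condition that defines $\Gamma$. Hence $g_1\su\su\simeq g_2\su\su$. Since $g_1$ and $g_2$ commute, also $g_1^{-1}\su\su\simeq g_2^{-1}\su\su$. Passing to right adjoints completes the proof of \eqref{R1}.

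\subsection{Koszul complexes and the curl}\label{sec:curl}
Let $N\ge1$ and $\{a,b\}=\{1,2\}$. Let $\xi_a$ be the eigenvalue of $X_a$ on $F_a^2/F_a^1$, a function on $Z_{N+1}$. On $P_N$ it is the pull-back of the first eigenvalue of $X_a$ on $Z_N$, which we also call $\xi_a$. Define
\[
Q_a=\{\ell_b\subset F_a^2,\ (X_a-\xi_a)\ell_b=0,\ Y\ell_b\subset\ell_b,\ J\ell_b=0\}\subset Z_{N+1}.
\]
Let $p_a\colon Q_a\to Z_N\times A$ record the quotient by $\ell_b$ and the eigenvalues on $\ell_b$. The transverse fiber product of $P_N$ and $\Gamma_{a,1}$ maps isomorphically onto $Q_a$. So $Q_a$ is smooth of codimension $e$, the map $p_a$ is proper, and $g_a\sH$ has the kernel $\cO_{Q_a}\otimes(\det\cV^+/\ell_b)^2$.

We need a global Koszul resolution of $\cO_{Q_a}$. The operator $X_a-\xi_a$ induces a map $\cV^+/F_a^2\to q^2\cV^+/\ell_a$. Let
\[
\mathcal B_a=\{(v,w)\in\cV^+/F_a^2\oplus q^2\cV^+\ :\ (X_a-\xi_a)v\equiv w\bmod\ell_a\}.
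\]
It is an extension of $\cV^+/F_a^2$ by $q^2\ell_a$. Then $Q_a$ is the zero scheme of the regular section
\[
f_a\colon v\mapsto\bigl((v,(X_a-\xi_a)v),\ Yv,\ Jv\bigr)
\]
of the rank $e$ bundle
\[
\cN_a=\Hom\Bigl(\ell_b,\ \mathcal B_a\oplus(\wt Y)^{-1}\cV^+/\ell_b\oplus\bigoplus_j(\wt J_j)^{-1}\cO\Bigr).
\]
Let $\cH_a=q^2\Hom(\ell_b,\ell_a)\subset\cN_a$ and $\cG_a=\cN_a/\cH_a$. The following three facts hold on $P_N$.
\begin{itemize}
\item[(i)] The section $f_a$ lies in $\cH_a=q^2\cO$ and equals $x_a-\xi_a$.
\item[(ii)] The bundle $\ell\otimes\cG_a$ has rank $e-1$ and is filtered by pull-backs along $p$.
\item[(iii)] $\det\cN=\det\cG_a\otimes\Hom(\ell,F_a^2/\ell)$.
\end{itemize}
By (i), $D_a:=P_N\cap Q_a$ is the preimage under $p$ of the divisor $\{x_a=\xi_a\}$. On $D_a$ we have $p_a=p$.

\begin{proposition}\label{prop:curl}
The functors $\sH^Rg_a\sH$ and $\sH^Rg_a^{-1}\sH$ are the tensor products with $\varpi\,\cO_{\{x_a=\xi_a\}}[1]$ and $q^2\cO_{\{x_a=\xi_a\}}[-1]$ respectively.
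\end{proposition}

\begin{proof}
By (i), $\mathit{Tor}_k(\cO_{P_N},\cO_{Q_a})=\Lambda^k\cG_a^\vee|_{D_a}$. The twists by $\det\cV$ cancel on $D_a$. So the kernel of $\sH^Rg_a\sH$ is filtered by the direct images on the diagonal of
\[
\Lambda^k\cG_a^\vee\otimes\det\cN|_{D_a}[k-e],\qquad 0\le k\le e-1 .
\]
By (ii), the $k$-th term has degree $k-e$ on the fibers $\PP^{e-1}$. Only $k=0$ survives. By Lemma~\ref{lem:hecke} it contributes $\chi^{-e}\varpi[1-2e]$, which acts on factorizations as $\varpi[1]$.

For $g_a^{-1}$, formula \eqref{eq:inverse} adds the twist $q^2\Hom(F_a^2/\ell,\ell)$, of degree $1$. Now only $k=e-1$ survives. By (iii) it contributes $q^2[-1]$.
\end{proof}

The complex $\kappa^\vee\otimes\kappa$ is the Koszul complex of $(y,x_1-x_2)$. Hence the direct image to $Z_N$ of $\cM\otimes\kappa^\vee\otimes\kappa\otimes\cO_{\{x_a=\xi_a\}}$ is $\cM$. After the normalization of $\sigma_1$ and $\sigma_1^*$, both shifts in Proposition~\ref{prop:curl} become $q^{m-n+1}[-m]$. This cancels the normalization of $\sa$, and \eqref{R2} follows.

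\subsection{Exchange of a cup and a cap}\label{sec:exchange}
Let $N\ge1$, and let $A'$ be a second copy of $A$.

\begin{proposition}\label{prop:exchange}
The functor $\sH^Rg_1^{-1}g_2\sH$ from $Z_N\times A$ to $Z_N\times A'$ is isomorphic to the composition
\[
\MF(Z_N\times A)\xrightarrow{\ \sH^R\ }\MF(Z_{N-1}\times A\times A')\xrightarrow{\ \sH\ }\MF(Z_N\times A'),
\]
in which $\sH^R$ creates the factor $A'$ and $\sH$ absorbs the factor $A$. The same holds with $g_1$ and $g_2$ interchanged.
\end{proposition}

Applying this to $\cM\boxtimes\kappa$ and pairing with $\kappa^\vee$ on $A'$ gives \eqref{R3}.

\begin{proof}
By symmetry it is enough to prove the first statement. The kernel of the displayed composition is supported on the smooth irreducible variety
\[
Z_-=P_{N-1}\times_{Z_{N-1}}P_{N-1}.
\]
There it equals $\det\cN^-[2-e]$, where $\cN^-$ is the normal bundle of the first factor $P_{N-1}$ in $Z_N$.

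The functor $\sH^Rg_1^{-1}$ is right adjoint to $g_1\sH$. So the kernel of $\sH^Rg_1^{-1}g_2\sH$ is the direct image under $(p_2,p_1)$ of
\begin{equation}\label{eq:LHS}
\cO_{Q_1}\otimes\cO_{Q_2}\otimes\cL[-e],\qquad \cL=\det\cN_1\otimes\ell_2^2\otimes\ell_1^{-2}.
\end{equation}

\emph{Step 1: the main component.} On $Q_1$ the plane $K=F_1^2$ contains $\ell_1$ and $\ell_2$. The map $\delta\colon\ell_1\to K/\ell_2$ vanishes on the divisor $D=D_1$. Thus
\[
\cO(D)=\det K\otimes\ell_1^{-1}\otimes\ell_2^{-1},
\]
and this line bundle has degree $-1$ on the fibers $\PP^{e-1}$ of $p|_D$. By (i), the restriction of $f_2$ to $Q_1$ is a section of the vector bundle
\[
\cN_2'=\ker\bigl(\cN_2|_{Q_1}\to\cG_2|_D\bigr),\qquad 0\to\cH_2\to\cN_2'\to\cG_2(-D)\to0 .
\]
Let $\fY\subset Q_1$ be its zero scheme as a section of $\cN'_2$.

Near $D$, choose a basis $v,v'$ of $K$ with $\ell_2=\langle v\rangle$ and $\ell_1=\langle v+\delta v'\rangle$. Let $y_2$ be the eigenvalue of $Y$ on $\ell_2$. After division by $\delta$, the $\cG_2$-components of $f_2$ give the equations
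\[
v'\in F_2^2,\qquad (Y-y_2)v'\in\ell_1,\qquad Jv'=0.
\]
The remaining equation is $(X_2-\xi_2)\ell_1=0$. So $\fY\subset Z_{N+1}$ is defined by the following conditions: $F_1^2=F_2^2=K$, $JK=0$, and each of $X_1,X_2,Y$ preserves $K$ and acts on it by an element of
\[
\CC\cdot1+\Hom(K/\ell_2,\ell_1)=\CC\cdot1+\Hom(K/\ell_1,\ell_2).
\]
The same description clearly holds away from $D$. For fixed flags these conditions are linear of constant rank. Hence $\fY$ is smooth and irreducible. Its codimension in $Z_{N+1}$ is $2(N-1)+2+2N+2d=2e$, where the summands come from the flags, from $X_1$ and $X_2$, from $Y$, and from $J$. So $f_2$ is a regular section of $\cN_2'$.

\emph{Step 2: the rest of the intersection does not contribute.} We claim that the restriction map $\cO_{Q_1}\otimes\cO_{Q_2}\to\cO_\fY$ becomes an isomorphism after we twist by $\cL$ and push forward by $(p_2,p_1)$.

The cone of this map is supported on $D$, where $p_1$ and $p_2$ agree. Its direct image is therefore supported on the diagonal. So it vanishes if the direct image under $p_1$ alone vanishes, and this can be computed on $Q_1$.

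On $Q_1$ the map is the inclusion of Koszul complexes $\Lambda^\bullet\cN_2^\vee\to\Lambda^\bullet(\cN_2')^\vee$. The terms of its cokernel are filtered by the sheaves
\[
\Lambda^k\cG_2^\vee\otimes\cO_D(iD)\otimes(\cH_2^\vee)^{c},\qquad 1\le i\le k\le e-1,\quad c\in\{0,1\}.
\]
On the fibers of $p|_D$, the bundle $\cH_2$ has degree $0$ and $\cL$ has degree $1-e$. By (ii), the displayed sheaf twisted by $\cL$ is filtered by pull-backs twisted by $\cO(k-i+1-e)$. These degrees lie between $1-e$ and $-1$, so all the direct images vanish.

\emph{Step 3: the main component gives $Z_-$.} Define $\beta\colon\fY\to Z_-$ by $\cV^+\mapsto(\cV^+/\ell_1,\cV^+/\ell_2)$. On $\fY$ the eigenvalues on $\ell_1$ equal those on $K/\ell_2$, and the eigenvalues on $\ell_2$ equal those on $K/\ell_1$. So $(p_2,p_1)$ factors through $\beta$, and $\beta$ is proper.

Take a point of $Z_-$ at which the two triples of eigenvalues differ. At any preimage $\ell_1\ne\ell_2$, so $\cV^+$ is the fiber product of the two $N$-dimensional modules over their common quotient. This fiber product is stable. Indeed, a proper invariant subspace containing the $I_j$ would be the graph of an isomorphism over the common quotient, and the two triples would be equal. Hence $\beta$ is birational. Both varieties are smooth, so $\beta_*\cO_\fY=\cO_{Z_-}$.

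The divisor $\fY\cap D$ is the preimage under $p$ of a copy of $P_{N-1}$ in $Z_N\times A$. The map $\beta$ restricts to it as this $\PP^{e-1}$-bundle over the diagonal of $Z_-$. Thus $\beta_*\cO_{\fY\cap D}(iD)=0$ for $1\le i\le e-1$, and
\[
\beta_*\cO_\fY\bigl((e-1)D\bigr)=\cO_{Z_-}.
\]

It remains to compare line bundles on $\fY$. Put $\Omega=(\det\cV^+/K)^2\,(\wt Y)^{1-N}\prod_j(\wt J_j)^{-1}$. The definition of $\cN_1$ and \eqref{eq:normal} give
\[
\cL=\chi^{-1}\,\ell_1^{-1}\otimes\ell_2^{1-e}\otimes\det K\otimes\Omega,\qquad
\beta^*\det\cN^-=(K/\ell_1)^{2-e}\otimes\Omega .
\]
Hence $\cL=\chi^{-1}\beta^*\det\cN^-\otimes\cO\bigl((e-1)D\bigr)$. The direct image of \eqref{eq:LHS} is therefore $\chi^{-1}\det\cN^-[-e]$ on $Z_-$. On factorizations $\chi^{-1}\simeq[2]$, so Lemma~\ref{lem:fold} finishes the proof.
\end{proof}

\subsection{From the relations to tangles}
The next lemma completes the proof of Theorem~\ref{thm:main}. We apply it to triangulated categories and isomorphism classes of exact functors.

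\begin{lemma}\label{lem:tangles}
Suppose that objects $C(s,r)$ of some category carry commuting braid group actions $\sigma_i,\sigma_i^*$ and morphisms $\su,\sa$ that satisfy \eqref{R0}--\eqref{R3}. Then these data extend to a functor $\Phi$ on tangles with $\Phi(\mathbf b)=C(s,r)$. Every functor on tangles is isomorphic to the extension of its values on the standard tangles.
\end{lemma}

\begin{proof}
We use Turaev's presentation \cite{Tu}, \cite[Theorem XII.2.2]{Ka}. As a monoidal category, tangles are generated by the two upward crossings, two cups and two caps. The relations are:
\begin{itemize}
\item the zigzag identities, the braid relations and the removal of a curl;
\item the two half-turn rotations of a crossing are equal;
\item the two quarter-turn rotations of opposite crossings are mutually inverse.
\end{itemize}

Put $\tau_k=\sigma_k\cdots\sigma_1$ and $\tau^*_l=\sigma^*_l\cdots\sigma^*_1$, and let $\sh$ raise all indices by one. Send a crossing of the upward strands $i,i+1$, counted from the left, to $\sigma_i^{\pm1}$. Consider a cup or a cap, of either orientation, with $k$ upward strands on its left and $l$ downward strands on its right. Send it to
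\[
\su_{k,l}=\tau_k\tau_l^*\su\qquad\text{or}\qquad\sa_{k,l}=\sa\,(\tau_k\tau_l^*)^{-1}.
\]
Our hypotheses have three symmetries: exchanging $\sigma$ with $\sigma^*$; inverting all crossings; and reversing products while exchanging $\su$ with $\sa$ and inverting all crossings.

\emph{Distant generators commute.} When one of them is a crossing, this follows from \eqref{R0} and the braid relations. The same then holds for the $\sigma^*_i$. For $k\le k'$ and $l\le l'$ we have
\[
\tau_{k'+1}\sh(\tau_k)=\tau_k\tau_{k'+1}=\tau_k\sh(\tau_{k'})\sigma_1,
\]
and likewise for $\tau^*$. With $b=\tau_k\sh(\tau_{k'})\,\tau_l^*\sh(\tau^*_{l'})$, relations \eqref{R1} and \eqref{R3} give
\begin{gather*}
\su_{k'+1,l}\,\su_{k,l'}=b\,\sigma_1\su\su=b\,\sigma_1^*\su\su=\su_{k,l'+1}\,\su_{k',l},\\
\sa_{k,l'+1}\,\su_{k'+1,l}=\tau_{k'}\tau_l^*\,\bigl(\sa\,\sigma_1(\sigma_1^*)^{-1}\su\bigr)\,(\tau_k\tau^*_{l'})^{-1}=\su_{k',l}\,\sa_{k,l'}.
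\end{gather*}
The other cases follow by the symmetries.

\emph{Adjacent strands can be ignored.} Downward strands added on the left of a diagram, and upward strands added on its right, do not change the formulas. Put $b_{k,r}=\tau_k\sh(\tau_k)\cdots\sh^{r-1}(\tau_k)$. Then
\[
b_{k,r}\sigma_i=\sigma_{i+k}b_{k,r}\quad(i<r),\qquad b_{k,r+1}\tau_i=\tau_{k+i}\sh(b_{k,r})\quad(i\le r).
\]
So adding $k$ upward strands on the left conjugates the value of each generator, and hence of each diagram, by the braids $b_{k,r}$ of its source and target. The same holds for downward strands on the right.

\emph{Turaev's relations.} The four zigzags and the two curls evaluate to the expressions in \eqref{R2}. The two kinds of nested cups evaluate to $\su\su$ and $\sigma_1\sigma_1^*\su\su$. On both, $\sigma_1$ and $\sigma_1^*$ agree by \eqref{R1}. Together with the zigzags, this shows that both half-turn rotations of $\sigma_1^{\pm1}$ equal $(\sigma_1^*)^{\pm1}$.

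The quarter-turn rotations of $\sigma_1^{\pm1}$ are
\[
G_\pm=\sa\,\sigma_1^{-1\pm1}\sigma_1^*\,\su,\qquad G'_\pm=\sa\,(\sigma_1^*)^{-1}\sigma_1^{1\pm1}\,\su .
\]
By \eqref{R2}, $G_+=G'_-=1$. To compute $G'_+G_-$, replace the middle factor $\su\sa$ by $\sa\sigma_1(\sigma_1^*)^{-1}\su$. Then use $(\sigma_2^*)^{-1}(\sigma_1^*)^{-1}\sigma_2^*=\sigma_1^*(\sigma_2^*)^{-1}(\sigma_1^*)^{-1}$, relation \eqref{R1}, and the fact that $\sigma_1\sigma_2^2\sigma_1$ commutes with $\sigma_2$:
\begin{align*}
G'_+G_-&=\sa\sa\,(\sigma_2^*)^{-1}\,\sigma_1\sigma_2^2\sigma_1\sigma_2^{-2}\sigma_1^{-1}\,\su\su
=\sa\sa\,(\sigma_2^*)^{-1}\sigma_2^{-2}\sigma_1\sigma_2^2\,\su\su\\
&=\sa\,(\sigma_1^*)^{-1}\sigma_1^{-2}\,(\sa\sigma_1\su)\,\sigma_1^2\,\su=1 .
\end{align*}
Inverting all crossings gives $G_-G'_+=1$. So $\Phi$ is well defined, and it has the prescribed values on the standard tangles.

For the last statement, sort each sequence by pulling the downward strands to the left, over the upward ones. The conjugate of a generator by these sorting tangles is isotopic to the word in standard tangles that we assigned to it.
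\end{proof}

\section{Decategorification}\label{sec:K}

We bound $\bK(Z_N)$ from above by localization, and from below by a nondegenerate Markov trace.

\subsection{Fixed points}
To a word $\mathbf j=(j_1,\dots,j_N)$ in the letters $1,\dots,d$ attach the numbers
\begin{equation}\label{eq:spec}
\Lambda_i(\mathbf j)=z_{j_i}q^{\pm2k_i},\qquad k_i=\#\{i'>i: j_{i'}=j_i\},
\end{equation}
with the sign $+$ if $j_i$ is even and $-$ if it is odd. These numbers determine the word. The \emph{content} of $\mathbf j$ is $\nu=\sum_i\epsilon_{j_i}$. Let $\Lambda_i$ and $\Lambda_i^*$ be the tensor products with $(F_1^i/F_1^{i-1})^{-1}$ and $(F_2^i/F_2^{i-1})^{-1}$.

\begin{lemma}\label{lem:fixed}
The critical points of $W$ on $Z_N^{\TT_0}$ are nondegenerate. They correspond to the pairs $(\mathbf j,\mathbf j')$ of words of length $N$ with the same content. At such a point the line bundles $\Lambda_i$ and $\Lambda_i^*$ have $\TT_0$-characters $\Lambda_i(\mathbf j)$ and $\Lambda_i(\mathbf j')$.
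\end{lemma}

\begin{proof}
Since $W$ is $\TT_0$-invariant, the critical scheme of its restriction is the fixed subscheme of the critical scheme of $W$. Put $Y_1=Y+\sum_{j\text{ odd}}I_jJ_j$ and $Y_2=Y$. The critical equations are
\[
t_jI_j=0,\quad J_jt_j=0,\quad X_2=X_1+\sum_{j\text{ even}}I_jJ_j,\quad [X_a,Y_a]=0,\quad Y_aF_a^i\subset F_a^{i-1}.
\]
At a fixed point $\CC^N$ is a $\TT_0$-module. The $z$-grading splits it into the submodules $V_j$ generated by the $I_j$. The covector $J_j$ can be nonzero only in the weight of $t_jI_j$.

If $j$ is even, then on $V_j$ the operator $Y=Y_1=Y_2$ commutes with $X_1$ and $X_2$ and kills $I_j$. If $j$ is odd, then on $V_j$ the operator $X_1=X_2$ commutes with $Y$ and kills $I_j$. In both cases $t_j=0$ on $V_j$. So the weight of $t_jI_j$ does not occur, which gives $J=0$ and $X_1=X_2$.

Thus $V_j$ has a basis $\bar t_j^{\,k}I_j$, $0\le k<\nu_j$, and all weights of $\CC^N$ are simple. Each flag is a coordinate flag preserved by $X_1$ and $Y$. So it is given by a word $\mathbf j$ of content $\nu$, with the $i$-th step spanned by $\bar t_{j_i}^{\,k_i}I_{j_i}$. This gives the stated characters. Conversely, all such points are critical.

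The argument is valid over any Artinian local $\CC$-algebra, and leaves no free parameters. So the critical scheme is reduced.
\end{proof}

Such a point lies in $U^\mu(s,r)$ exactly when $\mathbf j$ and $\mathbf j'$ end in two specified words, of contents $\mu^-$ and $\mu^+$.

\begin{lemma}\label{lem:ch}
For an invariant open set $U\subset Z_N$ there is an injective map
\[
\ch\colon\bK(U)\to\bigoplus_o\kk ,
\]
where $o$ runs over the points of Lemma~\ref{lem:fixed} that lie in $U$. It commutes with restriction to smaller open sets. Tensoring by a line bundle multiplies $\ch_o$ by the character of its fiber at $o$.
\end{lemma}

\begin{proof}
The Hessian at $o$ of $W|_{U^{\TT_0}}$ pairs the weight $\chi^k$ with $\chi^{1-k}$, so it is equivariantly hyperbolic. For isolated critical points, the category of factorizations is generated up to summands by their structure sheaves, and it is determined by the formal neighborhoods \cite{Dy,Or,BFK}. By the Morse lemma and Kn\"orrer periodicity, the idempotent completion of $\MF(U^{\TT_0})$ is thus a sum of copies of $D^b(\operatorname{Rep}\TT_0)$, one for each $o$. The projection to the $o$-th copy is $\mathrm{RHom}(\mathcal S_o,-)$ for a summand $\mathcal S_o$ of $\cO_o$.

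Let $\ch_o(\cM)$ be the character of $\mathrm{RHom}(\mathcal S_o,\cM|_{U^{\TT_0}})$. For the direct image of an object of $\MF(U\times\mathbb A^k)$, this is the character of a finitely generated graded $\CC[\mathbb A^k]$-module, so it is a rational function. Hence $\ch$ is defined on $\bK(U)$. It has the last two properties.

For $\cM\in\MF(U\times\mathbb A^k)$, the Koszul resolution gives $(1-q^{-2})^k[\mathrm{pr}_*\cM]=[\cM|_{U\times0}]$. So $\bK(U)$ is spanned by coherent factorizations, and hence by coherent sheaves on $\{W=0\}$ \cite{EP}. By the localization theorem \cite{Th92}, it is spanned by direct images from $U^{\TT_0}$.

If $\gamma\in K_0(\MF(U^{\TT_0}))\otimes\kk$, then $\ch_o$ of its direct image is $\ch_o(\gamma)$ times the Euler class of the normal space of $U^{\TT_0}$ at $o$. This Euler class is nonzero. Finally, $\gamma$ is determined by the $\ch_o(\gamma)$, because $K_0$ of a dense triangulated subcategory injects into $K_0$ of the ambient category \cite{Th97}.
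\end{proof}

\subsection{The affine Hecke algebra}
Put $h=q-q^{-1}$. Let $\mathbf H_N$ be the affine Hecke algebra over $\kk$. It is generated by braid generators $T_i$ and commuting invertible elements $\Lambda_i$, with
\[
T_i-T_i^{-1}=h,\qquad\Lambda_i=T_i\Lambda_{i+1}T_i,\qquad T_i\Lambda_k=\Lambda_kT_i\quad(k\ne i,i+1).
\]
The map $\sh\colon\mathbf H_N\to\mathbf H_{N+1}$ raises indices by one.

The kernel \eqref{eq:inverse} is $q^2$ times the ideal of the divisor $\{L=L'\}\subset\Gamma$. This divisor lies in the diagonal, where it is cut out by the difference of two eigenvalues. So $g-q^{-2}g^{-1}=1-q^{-2}$ on $\bK(Z_N)$. Formula \eqref{eq:inverse} also says that $g_{1,i}^{-1}=q^2\Lambda_i^{-1}g_{1,i}\Lambda_{i+1}$. Hence $T_i=qg_{1,i}$ and $\Lambda_i$ define an action of $\mathbf H_N$ on $\bK(Z_N)$. The operators $T_i^*=qg_{2,i}$ and $\Lambda_i^*$ define a second action, which commutes with the first. We have $\sigma_i=\eta q^{n-m}T_i$ and $\sigma_i^*=\eta q^{n-m}T_i^*$. For $f\in\mathbf H_N$ we have $\su f=\sh(f)\su$ and $\sa\sh(f)=f\sa$.

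The same algebra acts on the representation-theoretic side, as in \cite{OrR}. Let $M_\lambda$ be a Verma module of $U_q(\gl_{m|n})$ with generic highest weight. It is simple, and $V\otimes M_\lambda=\bigoplus_jM_{\lambda+\epsilon_j}$ for suitable parities of the highest vectors. The squared braiding acts on the $j$-th summand by $q^{2(\lambda,\epsilon_j)}$ times a constant power of $q$. Choose $\lambda$ so that these eigenvalues are $z_1,\dots,z_d$, and put
\[
B_N=\End_{U_q}(V^{\otimes N}\otimes M_\lambda).
\]
Send $T_i$ to $\eta\check R_{i,i+1}$, and $\Lambda_i$ to the squared braiding of the $i$-th factor with everything on its right. This defines a homomorphism $\mathbf H_N\to B_N$. The Verma summands of $V^{\otimes N}\otimes M_\lambda$ are indexed by the words $\mathbf j$, and the $\Lambda_i$ act on them by \eqref{eq:spec}. Let $\pi_{\mathbf j}\in B_N$ be the corresponding idempotents.

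We recall the standard description of calibrated modules \cite{Ra}. Suppose that the $\Lambda_i$ act diagonalizably on a module, with joint eigenvalues of the form \eqref{eq:spec}. The intertwiner
\begin{equation}\label{eq:int}
T_i-\frac{h\Lambda_i}{\Lambda_i-\Lambda_{i+1}}
\end{equation}
swaps the eigenvalues of $\Lambda_i$ and $\Lambda_{i+1}$. On the eigenspace of $\mathbf j$ it is invertible if $j_i\ne j_{i+1}$, and zero otherwise. So each eigenvector generates a simple module $S_\nu$ that depends only on its content $\nu$, with a basis indexed by the words of that content.

It follows that $B_N=\bigoplus_\nu\End S_\nu$, and that $\mathbf H_N\to B_N$ is onto. By Lemmas~\ref{lem:fixed} and~\ref{lem:ch}, it also follows that $\mathbf H_N$ acts on $\bK(Z_N)$ through $B_N$, and that
\begin{equation}\label{eq:bound}
\dim\bK(Z_N)\le\dim B_N .
\end{equation}

\subsection{The Markov trace}
Let $\ptr\colon B_{N+1}\to B_N$ be the quantum partial trace over the leftmost factor. It is a map of $B_N$-bimodules. Isotopy gives
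\begin{equation}\label{eq:ptr}
\ptr(T_1)=\eta q^{m-n},\qquad \ptr\bigl(T_1\sh(f)T_1^{-1}\bigr)=\sh(\ptr f).
\end{equation}
Put $z_i^-=q^{-2}z_i$ for even $i$, and $z_i^-=q^2z_i$ for odd $i$.

\begin{lemma}\label{lem:bubble}
For $\pi_j\in B_1$, both $\ptr(\pi_j)$ and $\sa\,\pi_j\,\su(1)\in\bK(Z_0)=\kk$ are equal to
\[
\gamma_j=\frac{\eta\,q^{m-n}}{h}\cdot\frac{\prod_i(1-z_i^-/z_j)}{\prod_{i\ne j}(1-z_i/z_j)}\neq0 .
\]
\end{lemma}

\begin{proof}
Apply the first identity of \eqref{eq:ptr} to $V\otimes V\otimes M_{\lambda-\epsilon_i}$, and restrict to the summand $M_\lambda$ of $V\otimes M_{\lambda-\epsilon_i}$. The diagonal entries of $T_1$ are given by \eqref{eq:int}, so
\[
\sum_j\ptr(\pi_j)\frac{hz_j}{z_j-z_i^-}=\eta q^{m-n},\qquad i=1,\dots,d .
\]
This is an invertible Cauchy system. The $\gamma_j$ solve it, as one sees by evaluating the partial fraction expansion of $\prod_i(\zeta-z_i^-)/(\zeta-z_i)$ at $\zeta=z_i^-$.

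On the geometric side $P_0=\PP^{d-1}\times A$. By Lemma~\ref{lem:fold}, $\sa\Lambda_1^k\su(1)$ is the Euler characteristic of $\ell^{-k}\otimes\sum_i(-1)^i\Lambda^i\cN$ on $\PP^{d-1}$, multiplied by $(-1)^mq^{n-m-1}/(1-q^{-2})$. At the $j$-th fixed point, $\ell^{-1}$ has character $z_j$, the cotangent characters are $z_j/z_i$ for $i\ne j$, and the characters of $\cN$ are $z_j/z_i^-$. Therefore
\[
\sa\,\pi_j\,\su(1)=\frac{(-1)^mq^{n-m}}{h}\cdot\frac{\prod_i(1-z_j/z_i^-)}{\prod_{i\ne j}(1-z_j/z_i)} .
\]
This equals $\gamma_j$, because $\prod_iz_i/z_i^-=q^{2(m-n)}$.
\end{proof}

Put $\one_N=\su^N(1)$, and define $\varphi\colon B_N\to\bK(Z_N)$ by $\varphi(f)=f\cdot\one_N$.

\begin{proposition}\label{prop:phi}
The map $\varphi$ is an isomorphism. It takes left and right multiplication to the two actions of $\mathbf H_N$. Moreover $\su\varphi=\varphi\circ\sh$ and $\sa\varphi=\varphi\circ\ptr$.
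\end{proposition}

\begin{proof}
By \eqref{R0} and \eqref{R1}, $T_i\one_N=T_i^*\one_N$. The class $\one_N$ is represented by a sheaf on $\{F_1=F_2\}$, so $\Lambda_i\one_N=\Lambda_i^*\one_N$. This proves the statement about multiplication. The identity for $\su$ is clear.

We prove $\sa\varphi=\varphi\circ\ptr$ on $B_{N+1}$ by induction on $N$. The case $N=0$ is Lemma~\ref{lem:bubble}. For $N\ge1$, the normal form of \cite{La} shows that $\mathbf H_{N+1}$ is spanned, as a left $\sh(\mathbf H_N)$-module, by the elements $T_1\sh(f)$ and $T_1\sh(f)T_1^{-1}$ with $f\in\mathbf H_N$. Relations \eqref{R2} and \eqref{R3} give
\begin{align*}
\sa\varphi\bigl(T_1\sh(f)\bigr)&=\sa T_1\su\,\varphi(f)=\eta q^{m-n}\varphi(f),\\
\sa\varphi\bigl(T_1\sh(f)T_1^{-1}\bigr)&=\sa T_1(T_1^*)^{-1}\su\,\varphi(f)=\su\sa\,\varphi(f)=\varphi(\sh\ptr f).
\end{align*}
These agree with \eqref{eq:ptr}.

The kernel of $\varphi$ is a two-sided ideal of $B_N$. If it is nonzero, it contains some $\pi_{\mathbf j}$. But $\sa^N\varphi(\pi_{\mathbf j})=\ptr^N(\pi_{\mathbf j})$ is a product of numbers $\gamma_j$ computed for shifted generic weights, so it is nonzero. Hence $\varphi$ is injective. By \eqref{eq:bound} it is bijective.
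\end{proof}

\subsection{Weight spaces}
We now prove Theorem~\ref{thm:K}. By Proposition~\ref{prop:phi} and a dimension count, $\ch$ is bijective for $Z_N$. By Lemma~\ref{lem:ch} it is then bijective for $U=U^\mu(s,r)$. The restriction $\bK(Z_N)\to\bK(U)$ is the projection onto those joint eigenvectors of the $\Lambda_i,\Lambda_i^*$ whose words end in the two specified words.

These two words select summands $M_{\lambda+\mu^\mp}$ of $V^{\otimes|\mu^\mp|}\otimes M_\lambda$, which do not depend on $s$ and $r$. So $\varphi$ induces an isomorphism
\begin{align*}
\bK(U)&\cong\Hom_{U_q}\bigl(V^{\otimes s}\otimes M_{\lambda+\mu^+},\,V^{\otimes r}\otimes M_{\lambda+\mu^-}\bigr)\\
&\cong\Hom_{U_q}\bigl(M_{\lambda+\mu^+},\,(V^*)^{\otimes s}\otimes V^{\otimes r}\otimes M_{\lambda+\mu^-}\bigr).
\end{align*}
In the first line, $\sigma_i$ and $\sigma_i^*$ act by composition with $q^{n-m}\check R$ on the two sides, $\su$ acts by $\mathrm{id}_V\otimes-$, and $\sa$ acts by $\ptr$. In the second line, these operations become composition with the values of $\RT$ on the standard tangles.

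For a finite-dimensional module $E$, taking the coefficient of the highest vector gives an isomorphism
\[
\Hom_{U_q}(M_{\lambda+\mu^+},E\otimes M_{\lambda+\mu^-})\cong E_\mu
\]
that is natural in $E$. This is the expectation value of \cite{EV}. It is bijective because a generic Verma module is isomorphic to its contragredient. So $\Phi^\mu$ and $\RT$ agree on the standard tangles. By the last statement of Lemma~\ref{lem:tangles}, they agree on all tangles. \qed

\begin{proof}[Proof of Corollary~\ref{cor:link}]
Invariance and the Euler characteristic follow from the two theorems. Finite-dimensionality in each $q$-degree holds for every object of $\cC(Z_0)$.

For the unknot, the kernel of $\sH^R\sH$ is filtered by the $p_*\Lambda^k\cN[-k]$. By Lemma~\ref{lem:hecke} only $k=0$ and $k=d$ contribute. So, up to the normalizing shift, $\sa\su(\CC)$ is the cone of a $\CC[x]$-linear map $\varpi\,\CC[x]\to\CC[x]$, where $x=x_1$. If $m>0$, this map is zero for degree reasons. If $m=0$, it is a multiple of $x^n$. The multiple is nonzero, because $x_1$ vanishes on the critical locus in $Z_1$ and so acts nilpotently.
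\end{proof}

\section{Towards an action of the quantum group}\label{sec:next}

The statements in this section are open problems.

The first problem is to lift the Chevalley generators to functors between the categories $\cC^\mu(s,r)$ that commute with tangles. For $s=0$ and $m=n=1$, one would like to compare such functors with those of \cite{OR25}.

The second is to identify the link homology of Corollary~\ref{cor:link}. For a closed braid it is computed on the stable locus, with a Koszul differential that comes from the coupling to $J$. This resembles the definition in \cite{OR22}, and the unknot suggests Khovanov--Rozansky homology when $m=0$. We expect the theories to agree, but have not proved it.

Finally, the computations of section~\ref{sec:proof} use the coupling $\sum J_jt_jI_j$ only through its compatibility with the correspondences and through the character $\varpi$. With the coupling omitted, $\varpi$ becomes an independent grading. It would be interesting to compare the resulting functors with those of \cite{BC}.

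\end{document}
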